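\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,stmaryrd}

\title[A short proof of Girard's asymptotic formula]{A short proof of the asymptotic formula for the Davenport constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zero-sum sequences, Davenport constant, Erd\H{o}s--Ginzburg--Ziv constant, group algebras}
\subjclass[2010]{11B30, 11B75, 20K01}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\begin{abstract}
We give a short proof, from first principles, of Girard's theorem that $\mathsf{D}(C^r_n) \sim rn$ for fixed $r$, including his error term.
The theorem of Alon and Dubiner, on which the original proof rests, is replaced by linear algebra and one binomial identity.
We also show that the formula persists when $r$ grows slowly with $n$.
\end{abstract}

\maketitle

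All groups in this note are finite, Abelian and written additively, and $C_n$ stands for a cyclic group with $n$ elements.
The rank of a group $G$ is the least size of a generating set, and its exponent $\exp(G)$ is the least $m \ge 1$ for which the subgroup $mG=\{mg : g \in G\}$ is trivial.

\medskip
A sequence over $G$ is a finite list $S$ of elements of $G$, with repetitions allowed, and $\sigma(S)$ is the sum of its terms.
Subsequences are disjoint when they occupy disjoint sets of positions.
We call $S$ zero-sum if $\sigma(S)=0$, and zero-sum free if none of its non-empty subsequences is zero-sum.

\medskip
Let $\mathsf{d}(G)$ be the greatest length of a zero-sum free sequence over $G$.
The Davenport constant of $G$ is $\mathsf{D}(G)=\mathsf{d}(G)+1$; see \cite{GG06,GHK} for its role in combinatorics and in factorization theory.
Repeating $n-1$ times each element of a basis of $C^r_n$ produces a zero-sum free sequence, so that
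\begin{equation}
\label{lower}
\mathsf{D}(C^r_n) \ge r(n-1)+1.
\end{equation}
Equality holds when $n$ is a prime power or $r \le 2$ \cite{Olson}, and the question whether it always does goes back to van Emde Boas and Kruyswijk \cite{EK69}.
Girard \cite[Theorem 1]{Girard} showed that (\ref{lower}) is correct to first order.

\begin{theorem}
\label{asymptotic}
If $r \ge 1$ is fixed, then
$$\mathsf{D}(C^r_n) \underset{n \rightarrow +\infty}{\sim} rn.$$
\end{theorem}

Two recent papers bear on this result.
Wang \cite{Wang} obtained the bound $\mathsf{D}(C^r_n) \le \frac{16}{5}rn$ for all $n$ and $r$.
Gao, Geroldinger, Wang and Zeng \cite{GGWZ} proved that (\ref{lower}) is strict when $n>1$ is not a prime power and $r$ is large in terms of $n$, but is an equality when $n$ is large in terms of $r$.
Their proof of the latter statement uses Theorem \ref{asymptotic} as an ingredient.

\medskip
Our purpose is to prove Theorem \ref{asymptotic} in a short and self-contained way.
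We do so in the quantitative form of \cite[Theorem 2]{Girard}, with an explicit constant.
Write $P(n)$ for the largest prime power that divides $n$, where $P(1)=1$, and set $\gamma_r=\binom{2r}{r}$.

\begin{theorem}
\label{quantitative}
Let $n,r \ge 1$ be integers. Then
$$\mathsf{D}(C^r_n) \le r(n-1)+1+(\gamma_r-r)\left(\frac{n}{P(n)}-1\right).$$
\end{theorem}

The difficulty lies in finding short zero-sum subsequences.
Let $\eta(G)$ be the least length that forces a sequence over $G$ to have a non-empty zero-sum subsequence with at most $\exp(G)$ terms.
Asking for exactly $\exp(G)$ terms defines the Erd\H{o}s--Ginzburg--Ziv constant $\mathsf{s}(G) \ge \eta(G)$.
Girard starts from Olson's theorem for $C^r_{P(n)}$ and reaches $C^r_n$ by the inductive method, quoting the estimate $\eta(C^r_n)=O_r(n)$ of Alon and Dubiner \cite{AD95}.
That estimate is the deep part of the argument: its proof combines additive number theory with the expansion of Cayley graphs, controlled through their eigenvalues.

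\medskip
We keep Girard's outline, and show that the algebraic fact behind Olson's theorem also yields the required estimate, in a few lines.

\begin{theorem}
\label{short}
Let $p$ be a prime and $r \ge 1$ an integer. Then
$$\mathsf{s}(C^r_p) \le \gamma_r(p-1)+1.$$
\end{theorem}

For $r=1$ this is the theorem of Erd\H{o}s, Ginzburg and Ziv \cite{EGZ}, and our proof reduces to the known count modulo $p$ of the $p$-term subsequences of $2p-1$ residues (see \cite{AD93,Gao96}).
The idea in higher rank is to run the same count on $2p-1$ weighted blocks of terms.
The closest result we know is due to Zakharov \cite{Zakharov}, who proved by a much longer argument that $\mathsf{s}(C^r_p) \le 4^rp$ when $p$ is large in terms of $r$.
Counting the monomials of degree less than $r$, as we do below, already occurs in his bound for the weak Erd\H{o}s--Ginzburg--Ziv constant.
A recent preprint of Han and Zhang \cite{HZ} also concerns $\mathsf{s}(C^r_n)$.
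We have not been able to consult its text, and therefore make no claim of priority for Theorem \ref{short}.

\medskip
We begin with Olson's argument \cite{Olson}.
For a field $K$, the group algebra $K[H]$ has basis $(X^h)_{h \in H}$ and multiplication $X^gX^h=X^{g+h}$.
The coefficient of $X^0=1$ is called the constant term.

\begin{lemma}
\label{nilpotent}
Let $K$ be a field of characteristic $p$, and let $H=C_{q_1} \oplus \cdots \oplus C_{q_r}$, where each $q_i$ is a power of $p$.
Let $e_i$ generate $C_{q_i}$, and let $I$ be the ideal of $K[H]$ generated by the elements $y_i=X^{e_i}-1$.
Then $1-X^h \in I$ for all $h \in H$, and $I^N=0$ whenever $N>\sum_i(q_i-1)$.
In particular, $\mathsf{d}(H) \le \sum_i(q_i-1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{nilpotent}]
Each $X^h$ is a product of factors $1+y_i$, which gives the first claim.
The second follows from $y_i^{q_i}=X^{q_ie_i}-1=0$.
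Finally, if $h_1,\dots,h_N$ is zero-sum free, then $\prod_j(1-X^{h_j}) \in I^N$ has constant term $1$, so $I^N \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Apply Lemma \ref{nilpotent} with $K=\mathbb{F}_p$ and $H=C^r_p$, so that $I^{rp}=0$.
The vector space $V=K[H]/I^r$ is spanned by the monomials of degree less than $r$ in $y_1,\dots,y_r$.
Their number is $M=\binom{2r-1}{r}=\gamma_r/2$.

\medskip
Let $S$ be a sequence of $(2p-2)M+1$ elements of $H$, and attach to each term $h$ the image of $X^h$ in $V$.
Remove from $S$ a block of at most $M$ terms whose vectors span the vectors of all the terms.
Do the same with what remains, and so on, until $2p-2$ blocks $B_1,\dots,B_{2p-2}$ have been removed.
Some term $g$ is still there, and we let it form a last block $B_{2p-1}$.
The vector of $g$ lies in the span of every block.
So, for each $j \in \llbracket 1,2p-1 \rrbracket$, some linear combination $f_j$ of the elements $X^h$ with $h$ in $B_j$ satisfies
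$$f_j=X^g+u_j, \qquad u_j \in I^r.$$
With $J$ and $U$ running over subsets of $\llbracket 1,2p-1 \rrbracket$, expanding the products gives
\begin{equation}
\label{identity}
\sum_{|J|=p}\ \prod_{j \in J} f_j=\sum_{k=0}^{p}\binom{2p-1-k}{p-1}X^{(p-k)g}\sum_{|U|=k}\ \prod_{j \in U}u_j,
\end{equation}
because the number of sets $J$ of size $p$ containing a given set $U$ of size $k$ is
$$\binom{2p-1-k}{p-1}=\frac{(p+1-k)\cdots(2p-1-k)}{(p-1)!}.$$
Modulo $p$, this number is $1$ for $k=0$, and $0$ for $1 \le k \le p-1$.
The term $k=p$ in (\ref{identity}) vanishes as well, since it lies in $I^{rp}$.
Hence the right-hand side of (\ref{identity}) equals $X^{pg}=X^0$.
As the blocks are disjoint, the left-hand side is a linear combination of elements $X^{\sigma(T)}$, where $T$ is a subsequence of $S$ with $p$ terms.
One of these subsequences must therefore have $\sigma(T)=0$.
\end{proof}

Although we shall not need it, Harborth's inequality $\mathsf{s}(C^r_{ab}) \le \mathsf{s}(C^r_a)+a(\mathsf{s}(C^r_b)-1)$ \cite{Harborth} turns Theorem \ref{short} into $\mathsf{s}(C^r_n) \le \gamma_r(n-1)+1$ for all $n$.
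Since $\gamma_r \le 4^r$, this is a bound of the form conjectured in \cite{AD95}.

\medskip
It remains to apply the classical inductive method (see \cite[Section 5.7]{GHK}), which we do one prime at a time.

\begin{lemma}
\label{induction}
Let $G$ have rank at most $r$, and let $m \ge 1$ be an integer.
If $c$ is such that $\eta(C^r_\ell) \le c(\ell-1)+1$ for every prime $\ell \mid m$, then
$$\mathsf{d}(G)+c \le m\left(\mathsf{d}(mG)+c\right).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{induction}]
Let $\ell \mid m$ be prime, and note that $G/\ell G$ embeds in $C^r_\ell$.
From any $\ell\,\mathsf{d}(\ell G)+\eta(C^r_\ell)$ terms in $G$, we can thus remove, one after another, $\mathsf{d}(\ell G)+1$ non-empty subsequences, each having at most $\ell$ terms and its sum in $\ell G$.
A non-empty selection of these sums adds up to zero, so the original sequence is not zero-sum free.
Hence $\mathsf{d}(G) \le \ell\,\mathsf{d}(\ell G)+c(\ell-1)$, that is, $\mathsf{d}(G)+c \le \ell(\mathsf{d}(\ell G)+c)$.
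Since $\ell G$ again has rank at most $r$, we may iterate over the prime factors of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantitative}]
Put $G=C^r_n$, $q=P(n)$ and $m=n/q$.
Then $mG \simeq C^r_q$, so $\mathsf{d}(mG) \le r(q-1)$ by Lemma \ref{nilpotent}.
Theorem \ref{short} allows $c=\gamma_r$ in Lemma \ref{induction}, whence
\[
\mathsf{d}(G) \le mr(q-1)+\gamma_r(m-1)=r(n-1)+(\gamma_r-r)(m-1). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
As $n$ divides $P(n)!$, we have $P(n) \rightarrow +\infty$ with $n$.
The upper bound of Theorem \ref{quantitative} is therefore $rn+o(n)$, and so is the lower bound (\ref{lower}).
\end{proof}

The proof of the main theorem is now complete.
Any other constant admissible in Lemma \ref{induction} may replace $\gamma_r$, so \cite[Theorem 3]{Girard} is covered too.

\medskip
We end with two extensions.
The first recovers \cite[Theorems 4 and 5]{Girard}, again with an explicit constant.

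\begin{theorem}
\label{summand}
Let $L=C_{n_1} \oplus \cdots \oplus C_{n_s}$ and $r \ge 1$.
If $n \ge 1$ is a multiple of $\exp(L)$ and $q=P(n)$, then
$$\mathsf{D}(L \oplus C^r_n) \le r(n-1)+1+(\gamma_{r+s}-r)\left(\frac{n}{q}-1\right)+\frac{n}{q}\sum_{i=1}^{s}\left(\gcd(n_i,q)-1\right).$$
Consequently, $\mathsf{D}(L \oplus C^r_n) \sim rn$ as $n \rightarrow +\infty$ through the multiples of $\exp(L)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{summand}]
Put $G=L \oplus C^r_n$ and $m=n/q$.
Since $m$ and $q$ are coprime, we have $mG \simeq C^r_q \oplus \bigoplus_i C_{\gcd(n_i,q)}$.
Lemma \ref{nilpotent} bounds $\mathsf{d}(mG)$, and Lemma \ref{induction} in rank $r+s$, with $c=\gamma_{r+s}$, gives the inequality.
Its right-hand side is $rn+O_{L,r}(n/q)$, while $\mathsf{D}(G) \ge \mathsf{D}(C^r_n)>r(n-1)$.
\end{proof}

The second extension lets the rank grow.
It also provides another short proof of Theorem \ref{asymptotic}, with a weaker error term for fixed $r$, in which the pigeonhole principle takes the place of Theorem \ref{short}.
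The averaging step is a probabilistic form of the group algebra method of \cite{EK69}, an approach for which credit is due to Wang \cite{Wang}.
What we add is to use it only for a divisor of $n$ of size polynomial in $P(n)$.

\begin{theorem}
\label{uniform}
Let $n \ge 2$ and $r \ge 1$ be integers, and let $q=P(n)$. Then
$$\mathsf{D}(C^r_n) \le (1+\varepsilon)^2\,rn, \qquad \text{where } \varepsilon=\sqrt{\frac{(r+1)\log q}{q}}.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{uniform}]
Write $n=qmk$, where $m$ is the largest divisor of $n/q$ not exceeding $q^{r+1}$.
The prime $p$ dividing $q$ does not divide $m$, so some field $K$ of characteristic $p$ contains a primitive $m$-th root of unity $\omega$.
Let $(a_i,b_i)_{1 \le i \le N}$ be a zero-sum free sequence of length $N=\mathsf{d}(C^r_{qm})$ over $C^r_q \oplus (\mathbb{Z}/m\mathbb{Z})^r$.
For $z \in (\mathbb{Z}/m\mathbb{Z})^N$, consider
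$$\sum_{v \in (\mathbb{Z}/m\mathbb{Z})^r}\ \prod_{i=1}^{N}\left(1-\omega^{z_i+v \cdot b_i}X^{a_i}\right) \in K[C^r_q].$$
When the products are expanded, summing over $v$ removes every set of indices on which the $b_i$ have non-zero sum.
Only the empty set can then contribute to the constant term, which is thus $m^r \neq 0$.
So the product is non-zero for some $v$.
For this $v$, by Lemma \ref{nilpotent}, the number $Z_v$ of indices $i$ with $z_i+v \cdot b_i=0$ is at most $r(q-1)$.

\medskip
With $t=1/(1+\varepsilon)$, it follows that $t^{r(q-1)} \le \sum_v t^{Z_v}$ for every $z$.
Averaging over $z$, we get
$$t^{r(q-1)} \le m^r\left(1-\frac{1-t}{m}\right)^N \le m^re^{-(1-t)N/m}.$$
Take logarithms, and use $\log(1/t) \le \varepsilon$ and $\log m \le q\varepsilon^2$.
This yields
$$N \le rm(1+\varepsilon)(q-1+q\varepsilon) \le (1+\varepsilon)^2\,rqm-m.$$

Now let $\ell$ be any prime dividing $k$.
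Then $\ell \le q$, and $m\ell>q^{r+1}$ by the choice of $m$, so $m>q^r \ge \ell^r$.
Among $m(\ell-1)+1$ elements of $C^r_\ell$, some $\ell$ are therefore equal, and they sum to zero.
Hence Lemma \ref{induction} applies to the integer $k$ with $c=m$, and
\[
\mathsf{D}(C^r_n) \le \mathsf{d}(C^r_n)+m \le k(N+m) \le (1+\varepsilon)^2\,rn. \qedhere
\]
\end{proof}

Since $n$ divides $\operatorname{lcm}(1,\dots,q)$, Chebyshev's estimate $\log\operatorname{lcm}(1,\dots,q)=O(q)$ gives $\log n=O(q)$.
Theorem \ref{uniform} and (\ref{lower}) thus show that $\mathsf{D}(C^r_n) \sim rn$ whenever $n \rightarrow +\infty$ and $r=o(\log n/\log\log n)$.

\begin{thebibliography}{99}

\bibitem{AD93}
N. Alon and M. Dubiner, \emph{Zero-sum sets of prescribed size}, in: Combinatorics, Paul Erd\H{o}s is Eighty, Vol. 1, J\'anos Bolyai Math. Soc., Budapest, 1993, 33--50.

\bibitem{AD95}
N. Alon and M. Dubiner, \emph{A lattice point problem and additive number theory}, Combinatorica \textbf{15} (1995), 301--309.

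\bibitem{EK69}
P. van Emde Boas and D. Kruyswijk, \emph{A combinatorial problem on finite Abelian groups III}, Report ZW-1969-008, Mathematisch Centrum, Amsterdam, 1969.

\bibitem{EGZ}
P. Erd\H{o}s, A. Ginzburg and A. Ziv, \emph{Theorem in the additive number theory}, Bull. Res. Council Israel Sect. F \textbf{10} (1961), 41--43.

\bibitem{Gao96}
W. Gao, \emph{Two addition theorems on groups of prime order}, J. Number Theory \textbf{56} (1996), 211--213.

\bibitem{GG06}
W. Gao and A. Geroldinger, \emph{Zero-sum problems in finite abelian groups: a survey}, Expo. Math. \textbf{24} (2006), 337--369.

\bibitem{GGWZ}
W. Gao, A. Geroldinger, G. Wang and X. Zeng, \emph{A disproof of the van Emde Boas--Kruyswijk conjecture on the Davenport constant}, arXiv:2611.24775 (2026).

\bibitem{GHK}
A. Geroldinger and F. Halter-Koch, \emph{Non-unique factorizations. Algebraic, combinatorial and analytic theory}, Chapman \& Hall/CRC, 2006.

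\bibitem{Girard}
B. Girard, \emph{An asymptotically tight bound for the Davenport constant}, J. \'Ec. polytech. Math. \textbf{5} (2018), 605--611; arXiv:1709.08033.

\bibitem{HZ}
D. Han and H. Zhang, \emph{On the Erd\H{o}s--Ginzburg--Ziv problem for $\mathbb{Z}_n^r$}, arXiv:2610.40095 (2026).

\bibitem{Harborth}
H. Harborth, \emph{Ein Extremalproblem f\"ur Gitterpunkte}, J. Reine Angew. Math. \textbf{262/263} (1973), 356--360.

\bibitem{Olson}
J. E. Olson, \emph{A combinatorial problem on finite Abelian groups I, II}, J. Number Theory \textbf{1} (1969), 8--10 and 195--199.

\bibitem{Wang}
G. Wang, \emph{Disproving conjectures on the Davenport and Narkiewicz constants}, arXiv:2609.29878 (2026).

\bibitem{Zakharov}
D. Zakharov, \emph{Convex geometry and the Erd\H{o}s--Ginzburg--Ziv problem}, Discrete Anal. (2026); arXiv:2002.09892.

\end{thebibliography}

\end{document}
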